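\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\w}{\omega}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Novikov inequalities for arbitrary smooth closed 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Novikov inequalities, twisted by a flat bundle, for every smooth closed 1-form on a closed manifold, with no condition on its zeros. The error term is identified with the number of exponentially small eigenvalues of the Witten Laplacian. The proof rests on the fact that a smooth closed 1-form is always exact near its zero set.

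The smoothness we require is asymptotically optimal. In dimension $n\ge7$, for periods of rank $r\ge4$, the inequalities hold in the class $C^{nr}$ and fail in the class $C^{(n-5)(r-1)-2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Novikov inequalities}
Let $\w$ be a real closed 1-form on a closed connected $n$-manifold $M$, with cohomology class $\xi$ and zero set $C$. The periods of $\w$ form a subgroup $\Gamma\subset\RR$, whose rank we denote by $r$. Given a flat complex vector bundle $(\F,\n)$ of rank $d$, put $\n_t=\n+t\w\wedge$. For all but finitely many real $t$, the $p$-th cohomology of $\n_t$ has the same dimension $\beta_p(\xi,\F)$, called the \emph{Novikov number}.

Novikov \cite{No} introduced these numbers to bound from below the number of zeros of a Morse form. Braverman and Farber \cite{BF} proved that, if $\w$ is non-degenerate in the sense of Bott, then
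\begin{equation}\label{E:BF}
\sum_{Z}\sum_i\lambda^{\ind Z+i}\dim H^i(Z;\F\otimes o(Z))
=\sum_p\lambda^p\beta_p(\xi,\F)+(1+\lambda)\mathcal Q(\lambda),
\end{equation}
where $\mathcal Q$ has non-negative integer coefficients. Here $Z$ runs over the components of $C$, and $o(Z)$ is the orientation bundle of the negative normal bundle of $Z$.

The hypothesis has since been weakened in several ways. Braverman and Silantyev \cite{BS} treat forms that are minimally degenerate in the sense of Kirwan. Fan and Jost \cite{FJ} obtain inequalities in terms of Conley indices. They need $C$ to have finitely many components and $\xi$ to vanish on each of them; their application to closed forms uses a retraction of a neighborhood onto each component. Burghelea \cite{Bu} develops a barcode theory for tame closed forms. For exact forms more is known. Kirwan and Penington \cite{KP} allow any smooth function with finitely many critical values, and Morse's cap numbers give inequalities for all continuous functions \cite{Mo,BMS}.

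In general, $C$ may have uncountably many components, and these need not be neighborhood retracts. Moreover, for $r\ge2$ the critical values of a primitive of $\w$ are dense as soon as $C\ne\emptyset$, so the zeros cannot be separated by intervals of regular values. In this paper we remove all assumptions on the zeros.

\subsection{Formulation of the main result}
We say that $\w$ is \emph{sufficiently smooth} if it is of class $C^k$ with $k\ge n\max(r,1)$. Every $C^\infty$ form qualifies. Our starting point is the following fact.

\begin{Thm}\label{T:exact}
A sufficiently smooth closed 1-form on a closed manifold is exact in a neighborhood of its zero set.
\end{Thm}

Farber, Kappeler, Latschev and Zehnder \cite[Lemmas 1 and 2]{FKLZ} proved this when $\xi$ is integral or $C$ is a Euclidean neighborhood retract.

Write $\w=df$ near $C$. By Sard's theorem, $f$ is constant on each connected component $Z$ of $C$. We define the \emph{critical groups} of $Z$ and the \emph{Morse numbers} of $\w$ by
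\begin{equation}\label{E:crit}
\begin{split}
H^p(\w,Z;\F)&=\varinjlim_{U\supset Z}H^p\big(U,\,U\cap\{f<f(Z)\};\F\big),\\
m_p(\w,\F)&=\sum_Z\dim H^p(\w,Z;\F),
\end{split}
\end{equation}
where $U$ runs over the open neighborhoods of $Z$. Throughout the paper, dimensions and counts take values in $\{0,1,\dots,\infty\}$. The numbers $m_p$ depend only on the germs of $\w$ and $\F$ along $C$. They are finite if $C$ has finitely many components (Section~\ref{SS:aux}). If $Z$ is non-degenerate in the sense of Bott, the Thom isomorphism gives
$$H^p(\w,Z;\F)=H^{p-\ind Z}(Z;\F\otimes o(Z)).$$

Fix metrics on $M$ and $\F$. Let $\mu^p_1(t)\le\mu^p_2(t)\le\cdots$ be the non-zero eigenvalues of $\n_t^*\n_t$ on $p$-forms. Let $q_p$ be the number of indices $j$ for which $\mu_j^p(t)$ decays exponentially as $t\to+\infty$. In particular, $q_{-1}=q_n=0$.

\begin{Thm}\label{T:main}
For every sufficiently smooth closed 1-form $\w$ and every flat complex vector bundle $\F$,
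\begin{equation}\label{E:main}
m_p(\w,\F)=\beta_p(\xi,\F)+q_p+q_{p-1},\qquad p=0,1,\dots,n.
\end{equation}
\end{Thm}

For Bott forms this is \eqref{E:BF}, with $\mathcal Q(\lambda)=\sum q_p\lambda^p$. In Theorem~\ref{T:field} we also prove the inequalities for $C^\infty$ forms over an arbitrary field.

Call a zero $x$ \emph{inessential} if some neighborhood of $x$ has a homeomorphism onto $\RR^n$ that takes $\{f=f(x)\}$ to a hyperplane, and takes $\{f<f(x)\}$ and $\{f>f(x)\}$ to its two sides. Here $f$ is a local primitive. Such zeros contribute nothing to \eqref{E:crit}, see Section~\ref{SS:levels}. Hence:

\begin{Cor}\label{C:iness}
If all the zeros of a sufficiently smooth closed 1-form are inessential, then all its Novikov numbers vanish.
\end{Cor}

\subsection{The role of smoothness}
For functions, the Morse inequalities need very little regularity. For closed 1-forms the situation is different.

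\begin{Thm}\label{T:example}
Let $n\ge7$, $r\ge4$ and $k=(n-5)(r-1)-2$. There exist a closed $n$-manifold and a closed 1-form on it, of class $C^k$ and with periods of rank $r$, such that all zeros are inessential and $\beta_1(\xi,\mathbb C)\ge1$. This form is not exact in any neighborhood of its zero set.
\end{Thm}

Thus no finite degree of smoothness suffices for Theorem~\ref{T:exact} or Corollary~\ref{C:iness}, even in dimension $7$. The least degree that suffices for given $n$ and $r$ is asymptotic to $nr$ as $n,r\to\infty$. We do not determine its exact value.

\subsection{The method of the proof}
Theorem~\ref{T:exact} follows from Yomdin's quantitative Sard theorem and a determinant estimate in the lattice of periods. It provides a function $g$ on $M$ with $dg=\w$ near $C$. An Agmon estimate shows that the number of exponentially small eigenvalues of the Witten Laplacian depends only on the germ of the form at its zeros. This reduces Theorem~\ref{T:main} to the form $dg$. For exact forms we express both sides of \eqref{E:main} through the barcode of $g$. On the spectral side this is done by the following theorem.

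\begin{Thm}\label{T:arr}
Let $\w$ be any bounded measurable closed 1-form. For $0\le p<n$ and $j\ge1$, the limit
$$\ell^p_j=\lim_{t\to+\infty}\frac1{2t}\log^+\frac1{\mu_j^p(t)}$$
exists and is finite, and $\ell^p_j\to0$ as $j\to\infty$. If $\w=dg$, then $\ell^p_j$ is the length of the $j$-th longest finite bar of $g$ in degree $p$, and is zero if there is no such bar.
\end{Thm}

For exact $\w$ and trivial $\F$, this is the Arrhenius law conjectured for all Lipschitz functions by Le Peutrec, Nier and Viterbo \cite[Main Conjecture]{LNV}. They proved it for functions with finitely many critical values.

\subsection{Contents}
Section~\ref{S:exact} contains the proof of Theorem~\ref{T:exact}. In Section~\ref{S:bars} we compute the Morse numbers of a function from its barcode. Theorem~\ref{T:arr} is proved in Section~\ref{S:spec}, and Theorem~\ref{T:main} in Section~\ref{S:proof}. The example of Theorem~\ref{T:example} is constructed in Section~\ref{S:example}.

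\section{Exactness near the zero set}\label{S:exact}

In this section we prove Theorem~\ref{T:exact}. We may assume that $r\ge1$, and we fix a finite $k\ge nr$ such that $\w$ is of class $C^k$. We use the theorem of Yomdin \cite{Yo}: \emph{the set of critical values of a $C^{k+1}$ function on a closed $n$-ball can be covered by $O(\delta^{-n/(k+1)})$ intervals of length $\delta$, as $\delta\to0$.}

\subsection{A family of graphs}
Cover $M$ by finitely many small convex balls $B_i$. Lift their closures to the universal cover and restrict a primitive of $\w$ to the lifts. This gives primitives $f_i$ on $\overline B_i$ such that, whenever $B_i\cap B_j\ne\emptyset$, the difference $c_{ij}=f_i-f_j$ is a constant belonging to $\Gamma$.

For $\delta>0$ define a graph $G_\delta$ as follows. Its vertices are the pairs $(i,J)$, where $J$ is a component of the open $\delta$-neighborhood of $f_i(C\cap\overline B_i)$ in $\RR$. The open sets
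$$V_{i,J}=B_i\cap f_i^{-1}(J)$$
cover $C$. Join distinct vertices $(i,J)$ and $(j,J')$ if $V_{i,J}\cap V_{j,J'}\ne\emptyset$, and label this oriented edge by $c_{ij}$. Put $N=\delta^{-n/(k+1)}$. By Yomdin's theorem there are $O(N)$ vertices, and their intervals have total length $O(N\delta)$.

The \emph{period} of a closed path in $G_\delta$ is the sum of its labels. Fix a norm $\|\cdot\|$ on $\Gamma\otimes\RR\cong\RR^r$.

\begin{Lem}\label{L:cycle}
The period $\gamma\in\Gamma\subset\RR$ of a simple cycle in $G_\delta$ satisfies $\|\gamma\|=O(N)$ and $|\gamma|=O(N\delta)$.
\end{Lem}

\begin{proof}
The cycle has $O(N)$ edges and the labels lie in a fixed finite set. This gives the first bound. Let $(i_a,J_a)$ be the vertices in cyclic order, and choose $x_a\in V_{i_a,J_a}\cap V_{i_{a+1},J_{a+1}}$. Then
$$\gamma=\sum_a\big(f_{i_a}(x_a)-f_{i_{a+1}}(x_a)\big)=\sum_a\big(f_{i_a}(x_a)-f_{i_a}(x_{a-1})\big).$$
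The absolute value of the $a$-th term of the last sum is at most the length of $J_a$.
\end{proof}

\subsection{Vanishing of the periods}
Let $W_\delta\subset\Gamma\otimes\QQ$ be the span of the periods of all closed paths in $G_\delta$. It is spanned by the periods of simple cycles. For $\delta'<\delta$, inclusion of intervals gives a map of graphs $G_{\delta'}\to G_\delta$ that preserves labels. Hence $W_{\delta'}\subset W_\delta$, and $W_\delta$ equals a fixed space $W$ for all small $\delta$.

Suppose that $\rho=\dim W\ge1$, and fix a basis $e_1,\dots,e_\rho$ of $W\cap\Gamma$. For small $\delta$, choose simple cycles in $G_\delta$ with linearly independent periods $\gamma_a=\sum_bA_{ab}e_b$, $1\le a\le\rho$. The matrix $A$ is integral and non-singular, and its entries are $O(N)$. Regard these equalities as relations between real numbers. Cramer's rule and Lemma~\ref{L:cycle} give
$$0<|e_1|\le|e_1\det A|=O(N^{\rho-1})\,O(N\delta)=O\big(\delta^{1-nr/(k+1)}\big).$$
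This is impossible as $\delta\to0$. So $W=0$.

Therefore, for small $\delta$, there are real numbers $b_{i,J}$ with $c_{ij}=b_{i,J}-b_{j,J'}$ on every edge. The functions $f_i-b_{i,J}$ on the sets $V_{i,J}$ agree on overlaps, and define a primitive of $\w$ near $C$. \qed

\section{The Morse numbers of a function}\label{S:bars}

In this section $\F$ is a local system of finite-dimensional vector spaces over any field $\Bbbk$, and $g$ is a continuous function on $M$. The result is a version of Morse's theory of caps \cite{Mo,BMS}, stated in terms of the groups \eqref{E:crit}.

\subsection{Barcodes}\label{SS:bars}
Call a finite open cover $\{U_i\}$ of $M$ \emph{$\eps$-fine} if $g$ varies by less than $\eps$ on each $U_i$, and each non-empty intersection $U_I=\bigcap_{i\in I}U_i$ is a relatively compact convex domain in some chart. Covers by small geodesic balls have this property. Choose $x_i\in U_i$, and let $M_s$ be the union of the $U_i$ with $g(x_i)<s$. Then
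\begin{equation}\label{E:inter}
\{g<s-\eps\}\subset M_s\subset\{g<s+\eps\}.
\end{equation}

Put $W_s=H_p(\{g<s\};\F^*)$. By \eqref{E:inter}, the maps $W_s\to W_{s'}$ have finite rank for $s<s'$. Also $W_s=\varinjlim_{s'<s}W_{s'}$. By \cite[Corollary 3.6]{CCS}, a family with these two properties is a direct sum of interval modules. The second property forces the intervals to have the form $(a,b]$ or $(a,\infty)$. They are the \emph{bars} of $g$ in degree $p$. By duality,
\begin{equation}\label{E:prod}
H^p(\{g<s\};\F)=\prod_{\text{bars containing }s}\Bbbk,
\end{equation}
compatibly with the restriction maps. There are $\dim H^p(M;\F)$ infinite bars. We denote the number of finite bars by $b_p(g)$.

The stability theorem \cite{CSGO} says that two such families which are $\eps$-interleaved, as in \eqref{E:inter}, have barcodes at bottleneck distance at most $\eps$. In particular, \emph{the lengths of their $j$-th longest finite bars differ by at most $2\eps$}, a missing bar having length zero. Comparison with $M_s$ shows that only finitely many bars of $g$ are longer than a given positive number.

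\subsection{The contribution of a level}\label{SS:levels}
For a compact set $K\subset g^{-1}(c)$ put
$$h^p(K)=\varinjlim_{U\supset K}H^p(U,U\cap\{g<c\};\F).$$
This is the cohomology of $K$ with coefficients in the complex of sheaves $R\Gamma_{\{g\ge c\}}\F$; see \cite[Ch.~II]{KS}. The stalk of this complex at $x\in g^{-1}(c)$ has cohomology $h^\bullet(\{x\})$. It vanishes if $\{g<c\}$ is topologically a half-space near $x$, that is, at regular points and at inessential zeros. If it vanishes at all points of $K$, then $h^\bullet(K)=0$.

\begin{Prop}\label{P:bars}
If $g$ is of class $C^n$, then
$$m_p(dg,\F)=\dim H^p(M;\F)+b_p(g)+b_{p-1}(g).$$
These numbers are finite if $g$ has finitely many critical values.
\end{Prop}

\begin{proof}
We show that both sides are equal to $\sum_{c\in\RR}\dim h^p(g^{-1}(c))$.

Let $K$ be the set of critical points on the level $c$. Then $h^p(g^{-1}(c))=h^p(K)$. Each component $Z$ of $K$ is the intersection of the clopen subsets $K'\subset K$ containing it, so $h^p(Z)=\varinjlim h^p(K')$. If a class in $h^p(K)$ vanishes on every component, then it vanishes on each member of a finite clopen partition of $K$, and so is zero. Conversely, classes on finitely many components extend to disjoint clopen sets, and hence to $K$. Thus $\dim h^p(K)=\sum_Z\dim h^p(Z)$. By Sard's theorem, each component of the critical set of $g$ lies on one level. Summation over $c$ therefore gives $m_p(dg,\F)$.

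On the other hand, excision gives
$$h^p(g^{-1}(c))=\varinjlim_{\eps\to0}H^p(\{g<c+\eps\},\{g<c\};\F).$$
Consider the restriction map from $\{g<c+\eps\}$ to $\{g<c\}$. By the exact sequence of the pair, $\dim h^p(g^{-1}(c))$ is the dimension of the limit of its kernels in degree $p$, plus that of the limit of its cokernels in degree $p-1$.

By \eqref{E:prod}, the kernel is the product over the bars of degree $p$ with $c\le a<c+\eps\le b$. Its image at a smaller value of $\eps$ involves only finitely many bars. Hence the limit is the direct sum over the bars with $a=c$. Summed over $c$, these dimensions give $\dim H^p(M;\F)+b_p(g)$.

The cokernel is the product over the bars of degree $p-1$ with $a<c\le b<c+\eps$. Its limit maps onto the product over the bars with $b=c$, and this map is an isomorphism if $b_{p-1}(g)<\infty$. So the sum of these dimensions is $b_{p-1}(g)$, whether this number is finite or not.

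The argument also shows that every finite endpoint of a bar is a critical value. If there are finitely many critical values, the lengths of the bars are thus bounded away from zero, and there are finitely many bars.
\end{proof}

\section{The small eigenvalues}\label{S:spec}

Here we prove Theorem~\ref{T:arr}. We combine the min-max principle of Dodziuk \cite{Do}, the homotopy invariance argument of Gromov and Shubin \cite{GS}, and a comparison with the \v Cech complex, which was used for the undeformed Laplacian by Mantuano \cite{Ma}. The point is that on an $\eps$-fine cover all the constants grow at most like $e^{O(\eps)t}$.

\subsection{Singular values of a complex}
Let $A$ be a complex of Hilbert spaces whose differential $D$ is bounded and has closed range. Write $[u]$ for the distance from $u$ to $\Ker D$, and set
$$\sigma_j^p(A)=\inf_L\ \max_{0\ne u\in L}\frac{\|Du\|}{[u]},\qquad x_j^p(A)=\log^+\frac1{\sigma_j^p(A)}.$$
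Here $L$ runs over the $j$-dimensional subspaces of $A^p/\Ker D$, and $\inf\emptyset=\infty$. For $K\ge1$, call two complexes \emph{$K$-equivalent} if there is a homotopy equivalence between them in which both chain maps and both homotopies have norm at most $K$.

\begin{Lem}\label{L:GS}
If $A$ and $B$ are $K$-equivalent, then $|x_j^p(A)-x_j^p(B)|\le\log(2K^2)$.
\end{Lem}

\begin{proof}
Let $a:A\to B$ and $b:B\to A$ be the chain maps, with $1-ba=Dh+hD$. Suppose that $\|Du\|\le\sigma[u]$, where $\sigma\le1/(2K)$. Then
$$[u]\le K[au]+K\sigma[u],$$
so $[u]\le2K[au]$ and $\|Dau\|\le2K^2\sigma[au]$. Hence $\sigma_j^p(B)\le2K^2\sigma_j^p(A)$ if $\sigma_j^p(A)<1/(2K)$. Otherwise $x_j^p(A)\le\log(2K)$. In both cases $x_j^p(A)\le x_j^p(B)+\log(2K^2)$, and the lemma follows by symmetry.
\end{proof}

\subsection{The \v Cech complex}
Let $\Omega_t$ be the complex of $\F$-valued $L^2$ forms $u$ with $\n u\in L^2$. We give it the differential $\n_t$ and the norm $(\|u\|^2+\|\n_tu\|^2)^{1/2}$. Since $\n_t-\n$ is bounded, the Laplacian $\Delta_t=\n_t^*\n_t+\n_t\n_t^*$ has form domain $H^1$ and discrete spectrum. The min-max principle gives
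\begin{equation}\label{E:sigma}
\sigma^p_j(\Omega_t)^2=\frac{\mu^p_j(t)}{1+\mu^p_j(t)}.
\end{equation}

Take a cover $\{U_i\}$ that is $\eps$-fine for the local primitives of $\w$, which are Lipschitz functions. Choose a primitive $f_I$ on each $U_I$ with $|f_I|\le\eps$. Let $\check C_t$ be the \v Cech complex of the sheaf of $\n_t$-flat sections. Its elements are collections $(e^{-tf_I}s_I)$, where $s_I$ is a $\n$-flat section over $U_I$. We give it the norm $(\sum\|s_I\|^2)^{1/2}$.

\begin{Lem}\label{L:cech}
For $t\ge0$, the complexes $\Omega_t$ and $\check C_t$ are $K_t$-equivalent with $K_t=O(e^{c\eps t})$, where $c$ depends only on $n$.
\end{Lem}

\begin{proof}
Let $E_t$ be the total complex of the \v Cech--de Rham double complex $\bigoplus_I\Omega_t(U_I)$, with graph norms. Its differential is $D=\delta+\n_t$, with the usual signs. Both $\Omega_t$ and $\check C_t$ map to $E_t$, with norm $O(e^{\eps t})$. A contraction of the cone of a chain map has a homotopy inverse and both homotopies among its matrix entries. So it suffices to contract the two cones by operators of norm $O(e^{c\eps t})$.

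The first cone is the double complex augmented by $\Omega_t$. A smooth partition of unity gives an operator $\kappa$ on it with $\delta\kappa+\kappa\delta=1$. The commutator of $\n_t$ with a function does not depend on $t$, so $\kappa$ is bounded uniformly in $t$. We have $D\kappa+\kappa D=1+R$, where $R=\n_t\kappa+\kappa\n_t$ commutes with $D$ and lowers the \v Cech degree. Thus $R$ is nilpotent, and $\kappa(1+R)^{-1}$ is a uniformly bounded contraction.

The second cone is the double complex augmented by $\check C_t$, placed in form degree $-1$. On a bounded convex domain, the $L^2$ de Rham complex augmented by the constants has an $L^2$-bounded contraction \cite[\S4]{IL}. Apply it on each $U_I$ in a flat frame, and conjugate by $e^{tf_I}$. We obtain $T$ with $\n_tT+T\n_t=1$ and with $L^2$ norm $O(e^{2\eps t})$. The identity gives the same bound in the graph norm. Now $DT+TD=1+R'$, where $R'=\delta T+T\delta$ commutes with $D$, has norm $O(e^{4\eps t})$, and lowers the form degree. Hence $(R')^{n+2}=0$, and $T(1+R')^{-1}$ is the required contraction.
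\end{proof}

\subsection{Existence of the limits}
In the coordinates $s_I$, the entries of the differential of $\check C_t$ are constant multiples of exponentials $e^{at}$ with $a\in\RR$. Each minor is therefore identically zero or asymptotic to a non-zero multiple of such an exponential. The product of the $i$ largest singular values of a matrix of fixed size is comparable to its largest $i\times i$ minor. It follows that the rank is constant for large $t$, and that each non-zero singular value is comparable to an exponential. So $x^p_j(\check C_t)/t$ has a finite limit, which is zero for large $j$.

By Lemmas~\ref{L:GS} and~\ref{L:cech} and by \eqref{E:sigma}, the upper and lower limits of $\frac1{2t}\log^+(1/\mu_j^p(t))$ lie within $2c\eps$ of this limit. Since $\eps$ is arbitrary, $\ell^p_j$ exists and tends to $0$ as $j\to\infty$.

\subsection{The exact case}
Let $\w=dg$. In the notation of Section~\ref{SS:bars}, put $g_I=\max_{i\in I}g(x_i)$ and $f_I=g-g_I$. Multiplication by $e^{tg}$ identifies $\check C_t$ with the \v Cech complex $\check C$ of $\F$, equipped with the norm
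$$\|s\|_t^2=\sum_I e^{-2tg_I}\|s_I\|^2.$$
Filter $\check C$ by the subcomplexes $\check C_{\ge a}$ of cochains supported on the $I$ with $g_I\ge a$. The quotient $\check C/\check C_{\ge a}$ computes $H^\bullet(M_a;\F)$.

By Barannikov's normal form \cite{Ba}, $\check C$ has a basis, adapted to the filtration, that consists of pairs $e,\delta e$ and of unpaired cocycles. Suppose that $e$ has degree $p$ and level $a$, and that $\delta e$ has level $b\ge a$. The pairs with $a<b$ correspond exactly to the finite bars $(a,b]$ of the family $M_s$ in degree $p$.

The change to this basis and its inverse both preserve the filtration. Hence, uniformly in $t\ge0$, the norm $\|\cdot\|_t$ is equivalent to the norm in which this basis is orthogonal and a basis vector of level $a$ has length $e^{-ta}$. The non-zero singular values of $\delta$ are thus comparable to the numbers $e^{-t(b-a)}$. So $\lim x^p_j(\check C_t)/t$ is the length of the $j$-th longest finite bar of $M_s$. By stability, it lies within $2\eps$ of the corresponding length for $g$. Letting $\eps\to0$ completes the proof of Theorem~\ref{T:arr}. \qed

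\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\subsection{Localization}
Let $\w$ be a closed form of class $C^1$, and put $Q_t(u)=\|\n_tu\|^2+\|\n_t^*u\|^2$. For an open set $U\subset M$, consider the min-max values of $Q_t$ on the $p$-forms of class $H^1$ with compact support in $U$. Let $n_p(\w,U)$ be the number of indices $j$ for which the $j$-th of these values is $O(e^{-at})$ for some $a>0$.

For large $t$, the Hodge decomposition shows that the spectrum of $\Delta_t$ on $p$-forms consists of $\beta_p(\xi,\F)$ zeros, the numbers $\mu^p_j(t)$ and the numbers $\mu_j^{p-1}(t)$. By Theorem~\ref{T:arr}, $q_p$ is the number of $j$ with $\ell^p_j>0$, and the remaining $\mu^p_j(t)$ are at least $e^{-o(t)}$. Hence
\begin{equation}\label{E:np}
n_p(\w,M)=\beta_p(\xi,\F)+q_p+q_{p-1}.
\end{equation}

\begin{Lem}\label{L:agmon}
If $U\supset C$, then $n_p(\w,U)=n_p(\w,M)$.
\end{Lem}

\begin{proof}
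The inequality $\le$ is clear. For the converse, recall that $\Delta_t=\Delta_0+tA+t^2|\w|^2$, where $A$ is bounded and of order zero \cite[Ch.~11]{CFKS}. Thus
$$Q_t(u)\ge\int(t^2|\w|^2-c_0t)|u|^2$$
for some $c_0>0$. Taking a small multiple of a cutoff function, we find a smooth $\varphi\ge0$ that vanishes near $C$, equals a constant $\delta>0$ outside a compact set $K\subset U$, and satisfies $|d\varphi|\le|\w|/2$.

Let $\Delta_tu=\mu u$ with $\mu\le1$ and $\|u\|=1$. Agmon's identity
$$Q_t(e^{t\varphi}u)=\mu\|e^{t\varphi}u\|^2+t^2\big\||d\varphi|e^{t\varphi}u\big\|^2$$
gives
$$\int\Big(\frac34t^2|\w|^2-c_0t-1\Big)e^{2t\varphi}|u|^2\le0.$$
For large $t$, the bracket is at least $1$ on $\supp\varphi$. Elsewhere it is at least $-c_0t-1$, and $e^{t\varphi}=1$. Therefore
$$\int_{M\setminus K}|u|^2\le(c_0t+1)e^{-2\delta t}.$$

Now fix $j$ such that the first $j$ eigenvalues of $\Delta_t$ on $p$-forms are $O(e^{-at})$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $K$. For every unit vector $u$ in the span of the first $j$ eigenforms, we get $\|\chi u\|=1-o(1)$ and $Q_t(\chi u)=O(e^{-at}+te^{-2\delta t})$, uniformly in $u$. Hence $n_p(\w,U)\ge j$.
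\end{proof}

\subsection{Reduction to an exact form}\label{SS:aux}
Let $\w$ be sufficiently smooth. By Theorem~\ref{T:exact}, there is a function $g_0$ on $M$, as smooth as the primitives of $\w$, with $dg_0=\w$ on a neighborhood $U_0$ of $C$. Take a cutoff $\chi\in C_c^\infty(U_0)$ equal to $1$ near $C$, and put
$$g=\chi g_0+(1-\chi)g_1,$$
where $g_1$ is a smooth Morse function. If $g_1$ is $C^1$-close to $g_0$, then $dg\ne0$ on the closure of $\{0<\chi<1\}$. So the critical set of $g$ consists of $C$ and finitely many other points, all non-degenerate. Let $\nu_p$ be the number of these extra points of index $p$. Then
\begin{equation}\label{E:mg}
m_p(dg,\F)=m_p(\w,\F)+d\nu_p.
\end{equation}
In particular, Proposition~\ref{P:bars} shows that $m_p(\w,\F)$ is finite if $C$ has finitely many components.

Choose an open set $U\supset C$ with $dg=\w$ on $\overline U$. Let $V$ be a union of small disjoint Morse charts around the extra points, with $\overline V\cap\overline U=\emptyset$. When working with $dg$, we change the metrics away from $U$ so that on $V$ the Riemannian metric is Euclidean and the metric of $\F$ is parallel. On each of these charts the Witten Laplacian of $dg$ is then the standard harmonic oscillator \cite[Ch.~11]{CFKS}. Cutting off its Gaussian ground states shows that $d\nu_p$ of the min-max values on $V$ are exponentially small. Comparison with the oscillator on $\RR^n$ bounds all the others from below by a positive multiple of $t$. Lemma~\ref{L:agmon}, applied to $dg$ and to $\w$, now gives
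$$n_p(dg,M)=n_p(dg,U\cup V)=n_p(\w,U)+d\nu_p=n_p(\w,M)+d\nu_p.$$
On the other hand, \eqref{E:np}, Theorem~\ref{T:arr} and Proposition~\ref{P:bars} give
$$n_p(dg,M)=\dim H^p(M;\F)+b_p(g)+b_{p-1}(g)=m_p(dg,\F).$$
By \eqref{E:mg}, it follows that $m_p(\w,\F)=n_p(\w,M)$. In view of \eqref{E:np}, this proves Theorem~\ref{T:main}. \qed

\subsection{Other fields}
Let $\F$ be a local system of rank $d$ over a field $\Bbbk$. Let $\Lambda$ be the field of series $\sum a_iT^{c_i}$ with $a_i\in\Bbbk$ and real $c_i\to+\infty$, and let $\Lambda_0$ be its valuation ring. The number $\beta_p(\xi,\F)$ is now defined as the dimension over $\Lambda$ of the cohomology of $\F\otimes\Lambda$, with monodromy twisted by $T^{\xi}$. It does not change when $\xi$ is replaced by $-\xi$, and for $\Bbbk=\mathbb C$ it agrees with the previous definition; cf.\ \cite{Fa}.

\begin{Thm}\label{T:field}
For every $C^\infty$ closed 1-form and every field $\Bbbk$, the equalities \eqref{E:main} hold with some $q_p\in\{0,1,\dots,\infty\}$, where $q_{-1}=q_n=0$.
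\end{Thm}

\begin{proof}
We use the Novikov complex \cite{No,La} of a Morse form in the class $\xi$, with a gradient satisfying the transversality condition. It is generated over $\Lambda$ by the fibers of $\F^*$ at the zeros. Its differential sums the signed parallel transports along connecting trajectories, each weighted by $T^E$. Here the \emph{energy} $E>0$ is the absolute value of the integral of the form along the trajectory. The Betti numbers of this complex are the $\beta_p(\xi,\F)$. For a Morse function, the filtered Morse complex computes the homology of the sublevel sets. By Barannikov's normal form, the non-zero entries in the Smith form of $\partial_{p+1}$ over $\Lambda_0$ are then the $T^\ell$, where $\ell$ runs over the lengths of the finite bars of degree $p$; cf.\ \cite{UZ}.

Take $g$ and $U$ as above, and an open set $U'$ with $C\subset U'\Subset U$. Choose Morse functions $g_i\to g$ in $C^1$ with $g_i-g$ supported in $U'$. Then $\w_i=\w+d(g_i-g)$ is a Morse form, with all its zeros in $U'$. Choose metrics, standard near the critical points of $g_i$ and converging outside $U'$, for which the gradients of both $g_i$ and $\w_i$ satisfy the transversality condition.

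There is $\delta>0$, independent of $i$, such that any trajectory that crosses $\overline U\setminus U'$ has energy at least $\delta$. The same holds for any connecting trajectory of $g_i$ that begins or ends at an extra point. Hence the differentials for $g_i$ and for $\w_i$ agree modulo $T^\delta$, apart from zero rows and columns. In particular, they have the same Smith exponents below $\delta$.

Put $\eps_i=2\|g_i-g\|_\infty$, and take $i$ so large that $\eps_i<\delta$. Let $s_p^i$ be the number of bars of $g_i$ of degree $p$ and of length at most $\eps_i$. By stability, $b_p(g_i)-s_p^i\to b_p(g)$. In the Novikov complex of $\w_i$, let $c^i_p$ be the dimension in degree $p$ and let $\rho^i_p$ be the rank of $\partial_{p+1}$. We have shown that $\rho^i_p\ge s^i_p$. Counting the generators of the Morse complex of $g_i$ gives
$$c_p^i+d\nu_p=\dim H^p(M;\F)+b_p(g_i)+b_{p-1}(g_i).$$
So, by Proposition~\ref{P:bars} and \eqref{E:mg}, the numbers
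$$c^i_p-s^i_p-s^i_{p-1}=\beta_p(\xi,\F)+(\rho^i_p-s^i_p)+(\rho^i_{p-1}-s^i_{p-1})$$
tend to $m_p(\w,\F)$. Pass to a subsequence along which every $\rho^i_p-s^i_p$ converges in $\{0,1,\dots,\infty\}$, and let $q_p$ be the limit.
\end{proof}

\section{Forms of finite smoothness}\label{S:example}

In this section we prove Theorem~\ref{T:example}. The notation is independent of that of the previous sections. We first construct a self-similar form with inessential zeros, which is very flat along a compact set $Z$. We then create a local minimum and a saddle, and push the saddle off to infinity along a tube that winds towards $Z$. Finally we remove the minimum by doubling.

\subsection{A self-embedding}
Fix a totally real number field $K\subset\RR$ of degree $r$, with embeddings $\tau_1=\mathrm{id},\tau_2,\dots,\tau_r$. Let $\Gamma$ be its ring of integers, with basis $\gamma_1,\dots,\gamma_r$. By Dirichlet's unit theorem, for arbitrarily large $\theta$ there is a unit $\lambda=\theta^{1-r}$ such that $|\tau_j\lambda|/\theta$ is bounded above and away from zero for $j\ge2$. The matrix of multiplication by $\lambda$ on $\Gamma$ has entries $O(\theta)$. In this subsection the implied constants do not depend on $\theta$.

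Let $\Sigma$ be a surface in the interior of the unit disc $D^2$, obtained by attaching $r$ disjoint bands to a smaller disc. Let $t_i\in[-1,1]$ be the coordinate along the $i$-th band. Identify $H_1(\Sigma;\ZZ)$ with $\Gamma$ by sending the loop through this band to $\gamma_i$. Fix a smooth function $h:\Sigma\to[-\frac34,\frac34]$ that equals $t_i$ on the part $\{|t_i|\le\frac12\}$ of the $i$-th band.

Choose smooth loops $c_i:\RR\to\Sigma$ that represent $\lambda\gamma_i$, have speed $O(\theta)$, and equal a base point $*$ outside $(-\frac18,\frac18)$. We can keep them at distance greater than a fixed $\eps>0$ from $\partial\Sigma$.

Put $l=n-6$ and $H=\Sigma\times D^2\times[-1,1]^l$. For $(x,w,a)\in H$ let $A_1=h(x)+a_l/8$. Let $\iota=c_i(A_1)$ if $x$ lies in the part $\{|t_i|\le\frac12\}$ of the $i$-th band, and $\iota=*$ otherwise. Then $\iota$ is smooth. Define a map of H\'enon type by
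$$\phi(x,w,a)=\big(\iota+\eps w,\ x,\ A_1,\ a_1/2,\dots,a_{l-1}/2\big).$$
It embeds $H$ in its interior, and acts on $H_1(H;\ZZ)=\Gamma$ as multiplication by $\lambda$. If the image point is $(X,W,A)$, the inverse is
$$x=W,\quad w=(X-\iota)/\eps,\quad a_j=2A_{j+1}\ \ (j<l),\quad a_l=8(A_1-h(W)),$$
where locally $\iota$ is either constant or equal to $c_i(A_1)$.

Put $\vartheta=\theta^{1/(l+1)}$, and measure tangent vectors in the norm
$$\max\big(|X|,\ |W|,\ \vartheta^l|A_1|,\ \vartheta^{l-1}|A_2|,\ \dots,\ \vartheta|A_l|\big).$$
The formulas show that $\|D\phi^{-1}\|\le L$, where $1<L=O(\vartheta)$. Since $k+1=(l+1)(r-1)-1$, we can fix $\theta$ so large that
\begin{equation}\label{E:small}
\lambda L^{k+1}<1,\qquad |\tau_j\lambda|>1\quad(j\ge2).
\end{equation}
From now on constants may depend on $\theta$. The chain rule and induction on $\nu$ give
\begin{equation}\label{E:chain}
\|D^\nu\phi^{-i}\|=O(L^{\nu i})\quad\text{on }\phi^i(H),\qquad1\le\nu\le k+1.
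\end{equation}

\subsection{A self-similar form}
Embed $H$ in the $(n-2)$-manifold $N=\Sigma'\times S^{n-4}$, where $\Sigma'$ is the double of $\Sigma$. As $N$ retracts onto $\Sigma$, it carries a smooth closed form $\alpha_0$ with period group $\Gamma$ whose period map on $H_1(H;\ZZ)=\Gamma$ is the inclusion into $\RR$.

The forms $\alpha_0$ and $\lambda(\phi^{-1})^*\alpha_0$ have the same periods on $\phi(H)$. So there is a smooth function $\psi$, supported in the interior of $H$, with $\phi^*(\alpha_0+d\psi)=\lambda\alpha_0$. Put
$$\alpha=\alpha_0+d\sum_{i\ge0}\lambda^i\,\psi\circ\phi^{-i},$$
each term being extended by zero. By \eqref{E:small} and \eqref{E:chain}, the series converges in $C^{k+1}$. By construction $\phi^*\alpha=\lambda\alpha$ on $H$. Since $\lambda L<1$, the form $\alpha$ vanishes on the compact set
$$Z=\bigcap_{i\ge0}\phi^i(H)=\phi(Z).$$

Let $\wt H\to H$ be the cover with group $\Gamma$, let $\wt Z$ be the preimage of $Z$, and let $\wt\phi$ be a lift of $\phi$. Then $\wt\phi(\gamma\cdot x)=(\lambda\gamma)\cdot\wt\phi(x)$, and $\wt\phi(\wt Z)=\wt Z$ because $\lambda$ is a unit. The next lemma uses the semiconjugacy construction of Franks \cite{Fr}.

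\begin{Lem}\label{L:G}
After replacing $\phi,\lambda,L$ by a common even power and choosing $\wt\phi$ suitably, there are continuous functions $G_1,\dots,G_r$ on $\wt H$ and a number $\kappa>0$ such that $dG_1=\alpha$ and
$$G_j(\gamma\cdot x)=G_j(x)+\tau_j\gamma,\qquad G_j\circ\wt\phi=(\tau_j\lambda)G_j,\qquad \max_j|G_j|\ge\kappa\ \text{ on }\wt Z.$$
\end{Lem}

\begin{proof}
Let $G_1$ be the primitive of $\alpha$ whose additive constant is fixed by $G_1\circ\wt\phi=\lambda G_1$. For $j\ge2$, take any continuous $G_j^0$ satisfying the first identity. The function $G^0_j\circ\wt\phi-(\tau_j\lambda)G^0_j$ is $\Gamma$-invariant, and so is bounded. Hence
$$G_j=\lim_{i\to\infty}(\tau_j\lambda)^{-i}\,G_j^0\circ\wt\phi^{\,i}$$
exists uniformly, and satisfies the first two identities.

Write $G=(G_j)$ and $\tau=(\tau_j)$. The set $G(\wt Z)\subset\RR^r$ is closed, being the sum of a compact set and the lattice $\tau(\Gamma)$. Our assumptions on $n$ and $r$ give $k+1\ge n-2$. So $G_1(\wt Z)$ has measure zero by Sard's theorem. As $\tau(K)$ is dense in $\RR^r$, there is $c\in K$ with $\tau(c)\notin G(\wt Z)$.

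Since $\lambda$ is a unit, $(1-\lambda^e)c\in\Gamma$ for some even $e>0$. Pass to $e$-th powers. Then compose $\wt\phi$ with the deck transformation $(1-\lambda)c$, and replace $G$ by $G-\tau(c)$. The two identities persist, and now $0\notin G(\wt Z)$.
\end{proof}

\subsection{A tube}
Let $B$ be the closed unit ball in $\RR^{n-2}$. The map $\phi$ now preserves orientation. We can therefore drag a small ball in $\wt H$ to its image under $\wt\phi$, by an isotopy that is stationary near both ends. Iterating, we get a smooth family of embeddings $e_s:B\to\operatorname{int}H$, $s\ge0$, with lifts satisfying $\wt e_{s+1}=\wt\phi\circ\wt e_s$. By Lemma~\ref{L:G},
\begin{equation}\label{E:growth}
G_j(\wt e_s(u))=O(|\tau_j\lambda|^s),\qquad 1\le j\le r.
\end{equation}

\begin{Lem}\label{L:gap}
There is $\kappa'>0$ such that $|G_1(\wt q)|\ge\kappa'\lambda^s$ whenever $\wt q\in\wt Z$ lies within distance $1$ of $\wt e_s(B)$.
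\end{Lem}

\begin{proof}
For $j\ge2$, equation \eqref{E:growth} gives $G_j(\wt q)=O(|\tau_j\lambda|^s)$. So there is a constant integer $i_0\ge0$ such that $|G_j(\wt q)|<\kappa|\tau_j\lambda|^i$ for $i=\lfloor s\rfloor+i_0$ and all $j\ge2$. Write $\wt q=\wt\phi^{\,i}(q')$ with $q'\in\wt Z$. Then $|G_j(q')|<\kappa$ for $j\ge2$. Hence $|G_1(q')|\ge\kappa$, and $|G_1(\wt q)|\ge\kappa\lambda^i\ge\kappa\lambda^{i_0}\lambda^s$.
\end{proof}

\subsection{Modification of the form}
Choose $m\ge1$ so large that $\mu=\lambda^{1/(2m+1)}\ge1/L$. On the torus $T^2=(\RR/4\ZZ)^2$, with coordinates $y,z$, take a smooth function $\rho$ with three properties: it is positive off the origin; it equals $(2m+1)y^{2m}+z^{2m}$ on $[-1,1]^2$; and its integral over the $y$-circle is a constant belonging to $\Gamma$. Put $p(y,z)=\int_0^y\rho\,dy$. On the square we have $p=y(y^{2m}+z^{2m})$.

The closed form $\w_0=\alpha+dp$ on $M_0=N\times T^2$ has period group $\Gamma$, and its local primitives are strictly increasing in $y$. On $H\times[-1,1]^2$, the map $\Phi(x,y,z)=(\phi(x),\mu y,\mu z)$ satisfies $\Phi^*\w_0=\lambda\w_0$, and \eqref{E:chain} holds for it.

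Let $T\subset M_0$ be the open tube of points $(e_s(u),y,\mu^s)$ with $s>s_0$, $|u|<1$ and $|y|<1$. On $T$ the form $\w_0$ has the primitive
$$f=G_1(\wt e_s(u))+p(y,\mu^s),\qquad f\circ\Phi=\lambda f,\qquad \partial f/\partial y>0.$$
Choose three smooth non-negative functions:
\begin{itemize}
\item $b(v)$, supported in $[1,2]$, such that $v-b(v)$ is negative somewhere in $[1,2]$ and has $0$ as a regular value;
\item $\chi(u)\le1$, supported in $\{|u|<1\}$, with $\chi(0)=1$ and with no other critical point in $\{\chi>0\}$;
\item $\zeta(s)$, equal to $0$ for $s\le s_0+1$ and to $1$ for $s\ge s_0+2$, with $\zeta'>0$ in between.
\end{itemize}
Fix $\eps'>0$ with $\eps'(2+\max b)<\kappa'$, and define $v$ on $T$ by $f=\eps'\lambda^sv$. Then $(s,u,v)$ are $C^{k+1}$ coordinates on $T$, in which $\Phi$ is the shift $s\mapsto s+1$. By \eqref{E:growth}, if $s_0$ is large, then $v$ takes all values in $[0,3]$ for each $s$ and $u$. On $T$ put
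$$P=\eps'\lambda^s\zeta(s)\chi(u)b(v),\qquad F=f-P=\eps'\lambda^s(v-\zeta\chi b),$$
and extend $P$ by zero to $M_0$. As $s\to\infty$ with $v$ bounded, the points of $T$ approach $Z\times\{0\}$. Hence $\supp P\subset T\cup(Z\times\{0\})$.

A partition of unity in $s$ gives $P=P_0+\sum_{i\ge0}\lambda^iP_1\circ\Phi^{-i}$, where $P_0$ and $P_1$ are $C^{k+1}$ functions with compact support in $T$. By \eqref{E:small} and \eqref{E:chain}, $P$ is of class $C^{k+1}$. So $\w_1=\w_0-dP$ is a closed form of class $C^k$.

\begin{Lem}\label{L:zeros}
The zeros of $\w_1$ in $T$ form a compact set on which $F<0$ and $v\ge1$. All the other zeros are inessential.
\end{Lem}

\begin{proof}
At a zero in $T$, the equation $\partial_vF=0$ reads $\zeta\chi b'=1$. So $\zeta$, $\chi$ and $b$ are positive there, and $1<v<2$. The equation $\partial_uF=0$ then gives $u=0$, and $\partial_sF=0$ becomes
$$(v-\zeta b)\log\lambda=\zeta'b.$$
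If $s\ge s_0+2$, we get $v-b(v)=0=1-b'(v)$, contrary to the choice of $b$. So $s_0+1<s<s_0+2$. Then $\zeta'b>0$, and hence $F<0$. This proves the first assertion.

For a zero outside $T$, let $f_0$ be the local primitive of $\w_0$ that vanishes at this zero. We claim that $f_0-P$ and $f_0$ have the same sign nearby. This suffices: since $f_0$ is strictly increasing in $y$, its zero set is locally the graph of a continuous function, with $f_0<0$ below and $f_0>0$ above.

Outside $T\cup(Z\times\{0\})$ the function $P$ vanishes locally, and the claim is clear. Consider a zero $(q,0)$ with $q\in Z$, and a nearby point $(s,u,v)\in T$ at which $P\ne0$. There $f_0=f-G_1(\wt q)$, where $\wt q$ is the lift of $q$ close to $\wt e_s(u)$. By Lemma~\ref{L:gap},
$$|f_0|\ge(\kappa'-2\eps')\lambda^s>\eps'\lambda^s\max b\ge P.$$
The claim follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:example}}
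Choose $\eta>0$ so small that $F<-\eta$ at all the zeros in $T$, and that the set
$$D=\{F\le-\eta,\ v\ge1\}\subset T$$
is non-empty. On $D$ we have $P\ge\eta$, so $D$ is compact. Since $F>0$ for $v=1$, the boundary of $D$ is a closed hypersurface contained in the regular level $\{F=-\eta\}$.

Let $W$ be the closure of the component of $M_0\setminus D$ that contains $N\times\{0\}$. Then $\partial W\ne\emptyset$. Let $M$ be the double of $W$, glued by means of the collar coordinate $F+\eta$ on the first copy and $-(F+\eta)$ on the second. This is a $C^{k+1}$ manifold, and we give it a compatible smooth structure. The form $\w$ equal to $\w_1$ on the first copy and to $-\w_1$ on the second is closed and of class $C^k$. By Lemma~\ref{L:zeros}, all its zeros are inessential.

A path in $W$ with ends on $\partial W$ can be closed up inside $T$ without changing the integral of $\w_1$. So all periods of $\w$ lie in $\Gamma$, and every element of $\Gamma$ is already a period on $N\times\{0\}$. The set $Z\times\{0\}$ consists of zeros. Each of its neighborhoods contains some $\phi^i(H)\times\{0\}$, on which the period group is $\lambda^i\Gamma=\Gamma$. Thus $\w$ is not exact near its zero set.

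Finally, let $\mathcal L_t$ be the flat line bundle on $M$ with monodromy $\exp(-t\int\w)$, where $t\ne0$. It has no non-zero flat section over either copy of $W$, and it is trivial over $\partial W$. The Mayer--Vietoris sequence gives an injection
$$0\ne H^0(\partial W;\mathcal L_t)\longrightarrow H^1(M;\mathcal L_t).$$
Hence $\beta_1(\xi,\mathbb C)\ge1$. \qed

\end{document}
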